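\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tW}{\widetilde{W}}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}

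\title{Reflection functors and the kernel of the monodromy representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a simple singularity, the kernel of the monodromy representation in vanishing homology is generated by the squares of the simple loops around the discriminant. Givental and Milanov relied on this fact to construct Hirota quadratic equations, and its extension to other singularities has been an open problem. We find all isolated hypersurface singularities for which the statement holds: they are the simple and the cusp singularities. Moreover, unless the singularity is simple, simple elliptic, or a cusp, the fundamental group of the complement of the discriminant modulo the squares is not residually finite. In that case no linear representation has the expected kernel. The proof extends the reflection functors of Crawley-Boevey and Holland from quivers to arbitrary exceptional collections.
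\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Givental \cite{Giv} discovered that the vertex operators of the $n$-KdV hierarchy are built from the periods of the $A_{n-1}$-singularity. Together with Milanov \cite{GM}, he used this observation to obtain Hirota quadratic equations for all simple singularities. One step of their proof is to check that a certain multivalued expression depends only on the monodromy of the vanishing cycles. This is a statement about all loops in the kernel of the monodromy representation. For a simple singularity the kernel is generated by the squares of the simple loops around the discriminant, so the check becomes a local computation at a Morse critical point.

Milanov has recently constructed Hirota equations for simple elliptic singularities \cite{Mi26}. He replaces the above step by an analytic argument (see also \cite{Mi19}), and he singles out the extension of the description of the kernel to other singularities as a major open problem. The problem is of independent interest. It asks whether the monodromy group is defined by the topology of the discriminant together with the relation that a reflection has order two. Equivalently, it asks whether the monodromy covering, which is the natural domain of the period map, becomes simply connected after it is completed over the generic points of the discriminant.

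In this paper we answer this question for all isolated hypersurface singularities, in any number of variables and of any modality.

\subsection{The monodromy representation}\label{sec:mon}

Let $f:(\CC^{n+1},0)\to(\CC,0)$ be a germ with an isolated critical point of Milnor number $N$. Adding squares of new variables does not change the discriminant, so we assume that $n$ is even and $n\geq 4$. Let $1,\phi_1,\dots,\phi_{N-1}$ represent a basis of the Jacobi algebra and put
\[
F(x,t)=f(x)+t_1\phi_1(x)+\cdots+t_{N-1}\phi_{N-1}(x),
\]
where $x$ is in a Milnor ball and $t$ is in a sufficiently small ball $M\subset\CC^{N-1}$. The \emph{discriminant} is the irreducible hypersurface of pairs $(t,\lambda)\in M\times\CC$ such that $\lambda$ is a critical value of $F(\cdot,t)$. Let $G(f)$ be the fundamental group of its complement. A \emph{simple loop} goes once around a generic point of the discriminant. The simple loops form a conjugacy class that generates $G(f)$.

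Let $Q$ be the Milnor lattice. We normalize the intersection form by $(\alpha|\alpha)=2$ for vanishing cycles $\alpha$. The monodromy representation $G(f)\to \operatorname{O}(Q)$ sends a simple loop to a reflection $v\mapsto v-(v|\alpha)\alpha$. Its image is the monodromy group $W(f)$. Put
\[
\tW(f):=G(f)/\langle \gamma^2\ |\ \gamma \mbox{ a simple loop}\rangle,\qquad
K(f):=\operatorname{Ker}\big(\tW(f)\to W(f)\big).
\]
The statement used in \cite{GM} is that $K(f)=1$ for simple singularities.

We use Arnold's notation \cite{AGV} up to stable equivalence. The singularity $T_{p,q,r}$, given by $x^p+y^q+z^r+axyz$, is \emph{simple elliptic} if $\frac1p+\frac1q+\frac1r=1$ and a \emph{cusp} if $\frac1p+\frac1q+\frac1r<1$ and $a\neq 0$. Three of the 14 exceptional unimodal families play a special role. They consist of the semi-quasi-homogeneous germs with the following principal parts:
\begin{equation}\label{three}
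\begin{array}{c|c|c|c|c}
\mbox{type} & \mbox{principal part} & \mbox{weights} & \mbox{degree } h & \mbox{Milnor lattice}\\ \hline
E_{12} & x^3+y^7+z^2 & 14,\,6,\,21 & 42 & E_8\oplus U\oplus U\\
Z_{11} & x^3y+y^5+z^2 & 8,\,6,\,15 & 30 & E_7\oplus U\oplus U\\
Q_{10} & x^2z+y^3+z^4 & 9,\,8,\,6 & 24 & E_6\oplus U\oplus U
\end{array}
\end{equation}
Here $U$ is the hyperbolic plane.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $f$ be an isolated hypersurface singularity.
\begin{enumerate}
\item[a)] If $f$ is simple or a cusp, then $K(f)=1$.
\item[b)] If $f$ is simple elliptic, then $K(f)\cong\ZZ$ is central and $\tW(f)$ is a linear group.
\item[c)] In all other cases, $K(f)$ contains an element of infinite order that belongs to every finite index subgroup of $\tW(f)$. In particular, $\tW(f)$ is not residually finite.
\item[d)] If $f$ has type $E_{12}$, $Z_{11}$, or $Q_{10}$, then $K(f)\cong\ZZ$ is central. For all remaining singularities in part c), the group $K(f)$ is neither central nor cyclic.
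\end{enumerate}
\end{theorem}

Finitely generated linear groups are residually finite by Malcev's theorem. Therefore we get the following corollary.

\begin{corollary}\label{cor:main}
The kernel of the monodromy representation is generated by the squares of the simple loops if and only if $f$ is simple or a cusp. The subgroup generated by these squares is the kernel of some finite dimensional representation of $G(f)$ if and only if $f$ is simple, simple elliptic, or a cusp.
\end{corollary}

Let us compare the theorem with earlier work. Parts a) and b) follow from results of Brieskorn \cite{Br}, Looijenga \cite{Lo78,Lo81}, and van der Lek \cite{vdL}. We include them to make the classification complete. For the three families \eqref{three}, part c) and the first statement of d) follow by combining Looijenga's period map \cite{Lo84} with a theorem of Deligne \cite{De} on central extensions of arithmetic groups. Such extensions were first used to obtain non-residually finite fundamental groups of algebraic varieties by Toledo \cite{To}.

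The closest result of a general nature that we know is due to Konno, Lin, Mukherjee, and Mu\~noz-Ech\'aniz \cite{KLMM}. Using Seiberg--Witten theory, they prove that the monodromy diffeomorphism of a non-simple weighted homogeneous singularity in three variables has infinite order. Squared Dehn twists are smoothly trivial in this dimension, so $K(f)$ is infinite for those singularities. Carlson and Toledo \cite{CT} proved that the monodromy representation of projective hypersurfaces has a large kernel, but they do not divide by the squares.

The new ingredient is a way to pass from \eqref{three} to an arbitrary singularity. Every $f$ in part c) deforms to some $g$ from \eqref{three}, and this gives a homomorphism $\tW(g)\to\tW(f)$. We have to prove that it is injective on $K(g)\cong\ZZ$. By Deligne's theorem, no finite dimensional representation of $\tW(f)$ can show this. We construct a permutation representation instead. It is motivated by Seidel's observation \cite{Se4} that in complex dimension two a squared Dehn twist becomes trivial after a deformation of the symplectic form. For quivers, the algebraic counterpart is the reflection functor of Crawley-Boevey and Holland \cite{CBH} for deformed preprojective algebras. We define such reflections for any full exceptional collection and apply them to the Fukaya--Seidel category of $f$. The group $K(g)$ is then detected by a shift of the grading, as in Seidel's work on graded Lagrangians \cite{Se00}.

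Theorem \ref{thm:main} does not give generators for $K(f)$ in the non-cyclic cases. We do not address that question here.

\subsection{Structure of the paper}

In Section \ref{sec:conn} we introduce connections on twisted complexes and the set on which the reflections will act. The reflections are constructed in Section \ref{sec:refl}. The main results there are Theorem \ref{thm:refl} and Proposition \ref{prop:cox}. These two sections use only linear algebra and standard facts about mutations. In Section \ref{sec:sing} we collect the input from singularity theory, symplectic geometry, and arithmetic groups. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Connections on twisted complexes}\label{sec:conn}

We fix an infinite field $\kk$ of characteristic $2$. This removes all signs, and it is sufficient for our purposes.

\subsection{Directed categories}

A \emph{directed category} $\cD$ of length $N$ is a $\ZZ$-graded dg category over $\kk$ with objects $\bE=(E_1,\dots,E_N)$ and finite dimensional morphism complexes, such that
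\[
\cD(E_i,E_i)=\kk\, e_i,\qquad \cD(E_i,E_j)=0\quad (i>j),
\]
where $e_i$ is the identity. A \emph{quasi-isomorphism} of directed categories is a dg functor that preserves the numbering of the objects and induces isomorphisms in cohomology.

Let $\cT$ be any dg category with objects $\bE$. For tuples $V=(V_1,\dots,V_N)$ and $V'$ of finite dimensional graded vector spaces put
\[
\cT(V,V'):=\bigoplus_{i,j}\Hom_\kk(V_i,V'_j)\otimes\cT(E_i,E_j),
\]
and let $d_0$ be the differential induced from $\cT$. A \emph{twisted complex} over $\cD$ is a pair $X=(V,\xi)$, where $\xi\in\cD(V,V)$ has degree $1$ and $d_0\xi+\xi^2=0$. Twisted complexes form a dg category $\Tw\cD$ with
\[
\hom(X,X')=\cD(V,V'),\qquad d\phi=d_0\phi+\xi'\phi+\phi\xi .
\]
We write $\Hom^p(X,X')$ for the cohomology of this complex. The homotopy category of $\Tw\cD$ is triangulated and $\bE$ is a full exceptional collection in it \cite{BK}.

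The diagonal component $\xi_{ii}$ is a differential on $V_i$. We call its cohomology $H(V_i)$ the \emph{multiplicity} of $E_i$ in $X$, and we call $X$ \emph{minimal} if all $\xi_{ii}$ vanish. We need two standard facts.
\begin{enumerate}
\item[(T1)] Every $X$ is strictly isomorphic to the direct sum of a minimal twisted complex and of complexes $A_i\otimes E_i$ with $A_i$ acyclic.
\item[(T2)] A homotopy equivalence between minimal twisted complexes is a strict isomorphism.
\end{enumerate}
The first one is Gaussian elimination. The second one holds because such a morphism is triangular with invertible diagonal.

Let $K_0\cong\ZZ^N$ be the Grothendieck group and $\chi$ the Euler pairing. Put
\[
(v|w):=\chi(v,w)+\chi(w,v),\qquad s_i(v):=v-(v|E_i)\,[E_i].
\]

\subsection{Connections}

Let $\kappa:K_0\to\kk$ be a homomorphism and $\kappa_i:=\kappa(E_i)$. For $\phi\in\hom(X,X)$ put
\[
\tr_\kappa(\phi):=\sum_{i=1}^N\kappa_i\tr(\phi_{ii}).
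\]
This trace vanishes in non-zero degrees, and
\[
\tr_\kappa(\phi\psi)=\tr_\kappa(\psi\phi),\qquad \tr_\kappa(d\phi)=0,\qquad \tr_\kappa(1_X)=\kappa(X).
\]

\begin{definition}
A \emph{$\kappa$-connection} on $X$ is a linear function $\theta$ on the space of closed degree $1$ endomorphisms of $X$ such that
\[
\theta(d\phi)=\tr_\kappa(\phi)\quad\mbox{for all }\phi\in\hom^0(X,X).
\]
\end{definition}

A connection exists if and only if $\tr_\kappa$ vanishes on $\Hom^0(X,X)$. In that case the connections form an affine space over $\Hom^1(X,X)^*$.

\begin{remark}
For representations of a quiver, this is Crawley-Boevey's description of the modules over the deformed preprojective algebra \cite{CB}. In general one should think of $(X,\theta)$ as a module over Keller's deformed $2$-Calabi--Yau completion \cite{Kel}. We will not use this interpretation.
\end{remark}

Let $\alpha:X\to Y$ be a homotopy equivalence with homotopy inverse $\alpha'$, so that $\alpha'\alpha=1+d\epsilon$. For a connection $\theta$ on $Y$ put
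\begin{equation}\label{transport}
(\alpha^*\theta)(\phi):=\theta(\alpha\phi\alpha')+\tr_\kappa(\epsilon\phi).
\end{equation}

\begin{lemma}\label{le:transport}
Formula \eqref{transport} defines a connection on $X$ that depends only on $\theta$ and on the homotopy class of $\alpha$. We have $1^*\theta=\theta$ and $(\alpha_2\alpha_1)^*=\alpha_1^*\alpha_2^*$.
\end{lemma}

\begin{proof}
If $\psi$ has degree $0$, then
\[
(\alpha^*\theta)(d\psi)=\tr_\kappa\big((1+d\epsilon)\psi\big)+\tr_\kappa(\epsilon\, d\psi)=\tr_\kappa(\psi).
\]
So $\alpha^*\theta$ is a connection. In particular, $\tr_\kappa$ vanishes on the closed endomorphisms of $X$, and hence adding a cocycle to $\epsilon$ does not change \eqref{transport}. If we add $d\eta$ to $\alpha$, then we may add $\alpha'\eta$ to $\epsilon$, and \eqref{transport} changes by
\[
\theta\big(d(\eta\phi\alpha')\big)+\tr_\kappa(\alpha'\eta\phi)=0 .
\]
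The same computation applies to $\alpha'$. For the composition we use the homotopy $\epsilon_1+\alpha_1'\epsilon_2\alpha_1$.
\end{proof}

We say that $(X,\alpha^*\theta)$ and $(Y,\theta)$ are isomorphic. Let $\cM(\cD)$ be the set of isomorphism classes of triples $m=(\kappa,X,\theta)$.

Let $\cD'$ be another directed category. A \emph{presentation} is a dg functor $\Phi:\cD'\to\Tw\cD$ that is cohomologically fully faithful and whose image generates. It extends to a quasi-equivalence $\Tw\cD'\to\Tw\cD$, denoted by the same letter. Every quasi-isomorphism is a presentation.

\begin{lemma}\label{le:pres}
A presentation induces a bijection
\[
\Phi^*:\cM(\cD)\to\cM(\cD'),\qquad (\kappa,\Phi X,\theta)\mapsto(\kappa\circ\Phi,X,\theta\circ\Phi).
\]
\end{lemma}

\begin{proof}
With respect to the decomposition $\Phi X=\bigoplus_i V_i\otimes\Phi E_i'$, the morphism $\Phi\phi$ is block triangular with diagonal blocks $\phi_{ii}\otimes 1$. Hence $\tr_\kappa(\Phi\phi)=\tr_{\kappa\circ\Phi}(\phi)$. Since $\Phi$ is an isomorphism on $\Hom^0$ and $\Hom^1$, the map $\theta\mapsto\theta\circ\Phi$ is a bijection between the connections on $\Phi X$ and those on $X$. It commutes with \eqref{transport}. Finally, every twisted complex is homotopy equivalent to some $\Phi X$, and every homotopy equivalence $\Phi X\to\Phi Y$ is homotopic to the image of a homotopy equivalence $X\to Y$.
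\end{proof}

\subsection{Mutations}\label{sec:mut}

Let $\cS$ be the set of pairs $(\cD,m)$, where $\cD$ is a directed category of length $N$ and $m\in\cM(\cD)$, modulo the equivalence relation generated by
\[
(\cD,m)\sim(\cD',j^*m)\quad\mbox{for quasi-isomorphisms } j:\cD'\to\cD .
\]
Let $\cS(\cD)\subset\cS$ be the image of $\cM(\cD)$. The numbers $\kappa_i$ and the graded dimensions of the multiplicities $H(V_i)$ depend only on the class $s\in\cS$. We denote these graded dimensions by $P_i(s)\in\ZZ[q,q^{-1}]$. They determine $[X]\in K_0$.

Recall the left mutation $L_EF:=\operatorname{Cone}(\Hom^\bullet(E,F)\otimes E\to F)$. The group $\fB:=\Br_N\ltimes\ZZ^N$ acts on the isomorphism classes of full exceptional collections \cite{Bo}. The subgroup $\ZZ^N$ shifts the objects, and the generators of the braid group act by
\[
\sigma_i\bE=(E_1,\dots,E_{i-1},\,L_{E_i}E_{i+1},\,E_i,\,E_{i+2},\dots,E_N).
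\]
For a full exceptional collection $\bE'$ of twisted complexes, let $\cD[\bE']$ be the directed category with morphism complexes $\hom(E_i',E_j')$ for $i<j$. It comes with a presentation $\Phi_{\bE'}:\cD[\bE']\to\Tw\cD$.

\begin{lemma}\label{le:mut}
\begin{enumerate}
\item[a)] The class of $(\cD[\bE'],\Phi_{\bE'}^*m)$ in $\cS$ does not change if we replace the $E_i'$ by homotopy equivalent objects.
\item[b)] The formula $b(\cD,m):=(\cD[b\bE],\Phi_{b\bE}^*m)$ defines an action of $\fB$ on $\cS$. The restriction of $b$ to $\cS(\cD)$ depends only on the isomorphism class of the collection $b\bE$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The claim is clear for strict isomorphisms. By (T1) and (T2) it remains to compare $E_i''$ with $E_i'=E_i''\oplus A_i$, where $A_i$ is contractible, say $1_{A_i}=d\epsilon_i$. Extending the morphisms between distinct objects by zero gives a quasi-isomorphism $j:\cD[\bE'']\to\cD[\bE']$. For a twisted complex $X$ over $\cD[\bE'']$ and a closed degree $1$ endomorphism $\phi$ of $X$ we have
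\[
\Phi_{\bE'}(jX)=\Phi_{\bE''}(X)\oplus\bigoplus_iV_i\otimes A_i,\qquad
\Phi_{\bE'}(j\phi)=\Phi_{\bE''}(\phi)\oplus\bigoplus_i\phi_{ii}\otimes 1 .
\]
The value of a connection on $\phi_{ii}\otimes1=d(\phi_{ii}\otimes\epsilon_i)$ is $\tr(\phi_{ii})\tr_\kappa(\epsilon_i)=0$. Hence $j^*\Phi_{\bE'}^*m=\Phi_{\bE''}^*m$.

b) Let $\Phi:\cD'\to\Tw\cD$ be a presentation and $\bE''$ a full exceptional collection in $\Tw\cD'$. Then $\Phi$ induces a quasi-isomorphism $\cD'[\bE'']\to\cD[\Phi\bE'']$ compatible with the functors to $\Tw\cD$. Moreover, $\Phi$ commutes with mutations up to homotopy equivalence. Taking for $\Phi$ a quasi-isomorphism, we see that $b$ is well defined on $\cS$. Taking $\Phi=\Phi_{b\bE}$, we see that we have an action. The last statement is part a).
\end{proof}

We will use the element $R\in\fB$ given by $\sigma_{N-1}\cdots\sigma_1$ followed by a shift of the last object:
\[
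R\,\bE=(L_{E_1}E_2,\dots,L_{E_1}E_N,\,E_1[-1]).
\]
Let $\cC$ be the triangulated subcategory generated by $E_1,\dots,E_r$. Let $S$ be its Serre functor and let $L_\cC=L_{E_1}\cdots L_{E_r}$ be the projection to its right orthogonal. The double dual of an exceptional collection is its image under the Serre functor \cite{Bo}. Therefore
\begin{equation}\label{Rr}
R^r\bE\cong\big(L_\cC E_{r+1},\dots,L_\cC E_N,\ SE_1[-1],\dots,SE_r[-1]\big).
\end{equation}

\section{Reflections}\label{sec:refl}

The reflections will be obtained by comparing $R$ with a second operation on $\cS$ that has the same effect on directed categories. For a quiver, this operation reverses the arrows at a source.

\subsection{Rotation}

Let $\cT=\cD\oplus\cD^*[-2]$ be the square zero extension of $\cD$ by its dual bimodule, that is,
\[
\cT(E_i,E_j)=\cD(E_i,E_j)\oplus\cD(E_j,E_i)^*[-2].
\]
Let $\omega_i\in\cT(E_i,E_i)$ be the degree $2$ element dual to $e_i$. Taking the coefficient of $\omega_i$ in a product gives a non-degenerate invariant pairing $\langle\ ,\ \rangle$ on $\cT$. Let us consider the equation
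\begin{equation}\label{MC}
d_0\zeta+\zeta^2=\sum_{i=1}^N\kappa_i\,1_{V_i}\otimes\omega_i,\qquad \zeta\in\cT(V,V),\quad \deg\zeta=1 .
\end{equation}
We call two solutions \emph{equivalent} if they are related by a sequence of the following operations and their inverses:
\begin{enumerate}
\item[(i)] a gauge transformation $\zeta\mapsto g\zeta g^{-1}+(d_0g)g^{-1}$, where $g\in\cT(V,V')$ is invertible of degree $0$;
\item[(ii)] taking the direct sum with a solution that has only one non-zero space $V_i$ and whose $e_i$-component is an acyclic differential.
\end{enumerate}

\begin{lemma}\label{le:MC}
The set $\cM(\cD)$ is in natural bijection with the set of pairs consisting of $\kappa$ and an equivalence class of solutions to \eqref{MC}.
\end{lemma}

\begin{proof}
We have $\cT(V,V)=\cD(V,V)\oplus\cD(V,V)^*[-2]$. Hence $\zeta=\xi+\ell$, where $\ell$ is a linear function on the degree $1$ part of $\cD(V,V)$. Equation \eqref{MC} says that $X=(V,\xi)$ is a twisted complex and that $\ell(d\phi)=\tr_\kappa(\phi)$. In other words, $\ell$ is an extension of a connection $\theta$ to the whole space $\hom^1(X,X)$.

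Two extensions of the same $\theta$ differ by $\eta\circ d$ for some $\eta\in\hom^2(X,X)^*$. This is exactly the effect of the gauge transformation $1+\eta$. The gauge transformations with $g\in\cD(V,V')$ are the strict isomorphisms, and every gauge transformation is a product of these two kinds. Operation (ii) adds a contractible summand. Therefore equivalent solutions define the same element of $\cM(\cD)$.

Conversely, let us decompose $X$ as in (T1). A cocycle between two different summands has a primitive between the same summands, so $\theta$ vanishes on it. We may therefore choose $\ell$ block diagonal, and then remove the contractible summands by (ii). By (T2), minimal solutions that define isomorphic connections are gauge equivalent.
\end{proof}

Let $\tau\cD$ be the directed subcategory of $\cT$ for the order $(E_2,\dots,E_N,E_1)$. We claim that $\cT$ is also the square zero extension of $\tau\cD$ by its dual, with the same elements $\omega_i$. Indeed, give weight $0$ to $\cD$ and weight $1$ to $\cD^*[-2]$. Then add $1$ to the weight of the morphisms with source $E_1$ and subtract $1$ from the weight of those with target $E_1$. We get a new grading of $\cT$ with values in $\{0,1\}$. Its weight $0$ part is $\tau\cD$, and the pairing identifies the weight $1$ part with $(\tau\cD)^*[-2]$. By Lemma \ref{le:MC} we obtain a bijection
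\[
\tau:\cM(\cD)\to\cM(\tau\cD).
\]

Let us write down $\tau^r$ for $1\leq r\leq N$. Let $\cD_{\leq r}$ and $\cD_{>r}$ be the full subcategories on the first $r$ and the last $N-r$ objects. We refer to them as the \emph{blocks}. A twisted complex over $\cD$ is a triple $X=(C,B,a)$, where $C\in\Tw\cD_{\leq r}$, $B\in\Tw\cD_{>r}$, and $a\in\hom^1(C,B)$ is closed. Its endomorphisms are the triples $(\gamma,\beta,u)$ with $\gamma\in\hom(C,C)$, $\beta\in\hom(B,B)$, and $u\in\hom(C,B)$. In $\Tw\tau^r\cD$ we have $\hom(B,C)=\hom(C,B)^*[-2]$. After choosing an extension $\ell$, a connection on $X$ takes the form
\begin{equation}\label{theta}
\theta(\gamma,\beta,u)=\ell_C(\gamma)+\ell_B(\beta)+\langle u,a^\dagger\rangle,
\end{equation}
where $a^\dagger\in\hom^1(B,C)$ is closed. The map $\tau^r$ exchanges the roles of $a$ and $a^\dagger$. It sends $(X,\theta)$ to the twisted complex $(B,C,a^\dagger)$ with the connection
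\begin{equation}\label{theta-rot}
\theta^\dagger(\gamma,\beta,v)=\ell_C(\gamma)+\ell_B(\beta)+\langle a,v\rangle,\qquad v\in\hom(B,C).
\end{equation}

\begin{proposition}\label{prop:rot}
\begin{enumerate}
\item[a)] The operation $\tau$ defines a permutation of $\cS$.
\item[b)] Let $b\in\fB$ be a product of shifts and of mutations inside the two blocks. Then $\tau^rb=b'\tau^r$, where $b'$ performs the same operations after the blocks have been exchanged.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi:\cD'\to\Tw\cD$ be a presentation that restricts to presentations of both blocks. Let $\cD''$ be the directed category that has the same blocks as $\cD'$ and
\[
\cD''(E_i',E_j')=\hom(\Phi E_i',\Phi E_j'),\qquad i\leq r<j .
\]
The transpose of $\Phi$ on the morphisms between the blocks, together with the identity on the blocks, is a quasi-isomorphism
$\Phi_1:\tau^r\cD''\to\tau^r\cD'$. The identity on the morphisms between the blocks, together with $\Phi$ on the blocks, is a presentation $\Phi_2:\tau^r\cD''\to\Tw\tau^r\cD$. We claim that
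\begin{equation}\label{nat}
\Phi_1^*\,\tau^r\,\Phi^*m=\Phi_2^*\,\tau^r m,\qquad m\in\cM(\cD).
\end{equation}
Indeed, we can represent $m$ by a connection \eqref{theta} on the image under $\Phi$ of a twisted complex $(C,B,a)$ over $\cD'$. By \eqref{theta-rot}, both sides of \eqref{nat} are represented by the twisted complex $(B,C,a^\dagger)$ over $\tau^r\cD''$ with the connection
\[
(\gamma,\beta,v)\mapsto\ell_{\Phi C}(\Phi\gamma)+\ell_{\Phi B}(\Phi\beta)+\langle\Phi a,v\rangle .
\]

If $\Phi$ is a quasi-isomorphism $\cD'\to\cD$, then $\Phi_2$ is a quasi-isomorphism too. Formula \eqref{nat} with $r=1$ shows that $\tau$ is well defined on $\cS$. It is invertible because $\tau^N=1$. For part b), take $\Phi=\Phi_{b\bE}$. Then $\Phi_1$ is the identity and $\Phi_2$ is the presentation that defines the action of $b'$.
\end{proof}

\subsection{The reflection in the first object}

Put
\[
x_1:=R^{-1}\tau:\cS\to\cS .
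\]

\begin{proposition}\label{prop:x1}
\begin{enumerate}
\item[a)] The operator $x_1$ commutes with the shifts and with $\sigma_2,\dots,\sigma_{N-1}$.
\item[b)] It permutes each of the sets $\cS(\cD)$. It replaces $\kappa$ by $\kappa\circ s_1$ and $[X]$ by $s_1[X]$.
\item[c)] If $\kappa_1\neq0$ for a class $s\in\cS$, then $x_1^2s=s$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Let $b$ be one of these operations and let $b'$ be as in Proposition \ref{prop:rot} with $r=1$. The collections $Rb\bE$ and $b'R\bE$ are isomorphic. Hence $Rb=b'R$ on $\cS$, while $\tau b=b'\tau$.

b) We use the block notation with $r=1$. Then $C=V\otimes E_1$ for a complex of vector spaces $V$. For $B\in\Tw\cD_{>1}$ put $W:=\hom(E_1,B)[1]$. A morphism $\beta:B\to B'$ induces a map $W\to W'$, which we denote by the same letter. Now $a:V\to W$ and $a^\dagger:W\to V$ are chain maps of degree $0$. In a morphism of degree $k$, the components $u:V\to W'$ and $v:W\to V'$ are linear maps of degree $k-1$. The pairings in \eqref{theta} and \eqref{theta-rot} are $\tr(a^\dagger u)$ and $\tr(av)$. The differential and the composition in $\Tw\cD$ are
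\begin{align*}
d(\gamma,\beta,u)&=(d\gamma,\ d\beta,\ du+a'\gamma+\beta a),\\
(\gamma_2,\beta_2,u_2)(\gamma_1,\beta_1,u_1)&=(\gamma_2\gamma_1,\ \beta_2\beta_1,\ u_2\gamma_1+\beta_2u_1).
\end{align*}

We define a dg functor $\Theta:\Tw\tau\cD\to\Tw\cD$. On objects,
\[
\Theta(B,V,a^\dagger):=(W\oplus V[-1],\,B,\,\mathrm{pr}),\qquad d(w,y)=(dw,\,dy+a^\dagger w),\quad \mathrm{pr}(w,y)=w .
\]
On morphisms,
\[
\Theta(\gamma,\beta,v):=(\Gamma,\beta,0),\qquad \Gamma(w,y)=(\beta w,\,vw+\gamma y).
\]
We have $\Theta E_1=E_1[-1]$, and $\Theta B=(W,B,1)$ is the mutation $L_{E_1}B$. Let us check that $\Theta$ is cohomologically fully faithful. The morphisms $\Theta B\to\Theta B'$ with $\beta=0$ form an acyclic subcomplex. The complex $\hom(\Theta E_1,\Theta B)$ is acyclic. Finally, $\Theta$ is an isomorphism on $\hom(B,E_1)=W^*[-1]$. So $\Theta$ is a presentation, and it factors through a quasi-isomorphism $\tau\cD\to\cD[R\bE]$. Therefore
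\begin{equation}\label{x1}
x_1(\cD,m)=(\cD,m'),\qquad\mbox{where}\quad \Theta^*m'=\tau m .
\end{equation}
The functor $\Theta$ does not change $B$, and it replaces the Euler characteristic $\chi(V)$ by $-\chi(E_1,B)-\chi(V)$. This is the reflection $s_1$. The formulas for $[X]$ and $\kappa$ follow.

c) Let us first bring $m$ to a normal form. We may assume that $V$ has zero differential. The definition of a connection, applied to $(\gamma,0,0)$, gives $a^\dagger a=\kappa_1\cdot 1_V$. Hence $p:=\kappa_1^{-1}aa^\dagger$ is an idempotent chain map of $W$, and $a$ identifies $V$ with its image. Write $\ell_C(\gamma)=\tr(\eta\gamma)$, where $\eta:V\to V$ has degree $-1$, and put $\nu:=\kappa_1^{-1}a\eta$. Conjugation by the strict automorphism $(1,1,\nu)$ sends $(\gamma,\beta,u)$ to $(\gamma,\beta,u+\nu\gamma+\beta\nu)$. It does not change $a^\dagger$ and it turns $\ell_C$ into $0$.

Thus $m$ has the following form. Suppose that $p$ is an idempotent chain map of $W$ and that $\ell_B$ satisfies
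\begin{equation}\label{moment}
\ell_B(d\beta)+\kappa_1\tr_W(\beta p)=\tr_\kappa(\beta),\qquad\beta\in\hom^0(B,B).
\end{equation}
Let $m(B,p,\ell_B)$ be the twisted complex $(\operatorname{Im}p,B,\mbox{inclusion})$ with the $\kappa$-connection
\[
\theta_p(\gamma,\beta,u)=\ell_B(\beta)+\kappa_1\tr(pu).
\]
Here we allow the differential of $\operatorname{Im}p$ to be non-zero.

Put $p':=1+p$ and $\kappa':=\kappa\circ s_1$. We have $\kappa_1'=\kappa_1$ and $\tr_{\kappa'}(\beta)=\tr_\kappa(\beta)+\kappa_1\tr_W(\beta)$. Hence \eqref{moment} also holds for $p'$ and $\kappa'$. It is sufficient to prove that
\begin{equation}\label{flip}
x_1\,m(B,p,\ell_B)=m(B,p',\ell_B).
\end{equation}
Let $V=\operatorname{Im}p$ and $V'=\operatorname{Im}p'$. Put $X'=(V',B,\mbox{inclusion})$ and $Y=\Theta(B,V,\kappa_1p)$. Define morphisms
\[
\alpha=(\alpha_0,1,u_0):Y\to X',\qquad \alpha'=(\alpha_0',1,0):X'\to Y,\qquad \epsilon=(\epsilon_0,0,0):Y\to Y
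\]
by the formulas
\[
\alpha_0(w,y)=p'w,\qquad u_0(w,y)=\kappa_1^{-1}y,\qquad \alpha_0'(w)=(w,0),\qquad \epsilon_0(w,y)=(\kappa_1^{-1}y,0).
\]
We have $(du_0)(w,y)=pw$ and $(d\epsilon_0)(w,y)=(pw,y)$. It follows that $\alpha$ and $\alpha'$ are closed, $\alpha\alpha'=1$, and $\alpha'\alpha=1+d\epsilon$.

Let $\phi=\Theta(\gamma,\beta,v)$ be closed of degree $1$. The second component of $\alpha\phi\alpha'$ is $\beta$. The third one is $\kappa_1^{-1}v|_{V'}$, which takes values in $V=\operatorname{Ker}p'$. Hence $\theta_{p'}(\alpha\phi\alpha')=\ell_B(\beta)$. Furthermore,
$\tr_{\kappa'}(\epsilon\phi)=\kappa_1\tr(\epsilon_0\Gamma)=\tr(av)$. By \eqref{transport} and \eqref{theta-rot},
\[
(\alpha^*\theta_{p'})(\phi)=\ell_B(\beta)+\tr(av)=\theta_p^\dagger(\gamma,\beta,v).
\]
In view of \eqref{x1}, this proves \eqref{flip}.
\end{proof}

\subsection{The braid group and the reflections}

Define recursively $x_{i+1}:=\sigma_ix_i\sigma_i^{-1}$. Recall the Hurwitz action of $\Br_N$ on $N$-tuples of elements of a group:
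\[
\sigma_i*(g_1,\dots,g_N)=(g_1,\dots,g_{i-1},\,g_ig_{i+1}g_i^{-1},\,g_i,\,g_{i+2},\dots,g_N).
\]
We call $\kappa$ \emph{generic} if $\kappa(v)\neq0$ for all $v\in K_0$ such that $\chi(v,v)$ is odd. Let $\cS^\circ(\cD)\subset\cS(\cD)$ be the subset of classes with generic $\kappa$.

\begin{theorem}\label{thm:refl}
\begin{enumerate}
\item[a)] For every $b\in\Br_N$ we have $(b^{-1}x_1b,\dots,b^{-1}x_Nb)=b*(x_1,\dots,x_N)$.
\item[b)] For $1\leq r\leq N$ we have $x_1\cdots x_r=R^{-r}\tau^r$.
\item[c)] Each $x_i$ restricts to an involution of $\cS^\circ(\cD)$ that replaces $[X]$ by $s_i[X]$.
\item[d)] If the collection $b\bE$ is isomorphic to $\bE$ up to shifts, then $b*(x_1,\dots,x_N)=(x_1,\dots,x_N)$ on $\cS^\circ(\cD)$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) It is sufficient to consider $b=\sigma_i$. We have $x_j=wx_1w^{-1}$ with $w=\sigma_{j-1}\cdots\sigma_1$. If $i>j$, then $\sigma_iw=w\sigma_i$. If $i<j-1$, then $\sigma_iw=w\sigma_{i+1}$. In both cases $\sigma_i$ commutes with $x_j$ by Proposition \ref{prop:x1}, a). The identity $\sigma_i^{-1}x_{i+1}\sigma_i=x_i$ is the definition. It remains to prove that
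\begin{equation}\label{artin}
\sigma_i^{-1}x_i\sigma_i=x_ix_{i+1}x_i^{-1}.
\end{equation}
Put $y:=R^{-1}x_1R$. By Proposition \ref{prop:x1}, a), we have $y=\sigma_1^{-1}x_1\sigma_1$. Moreover, $\tau^2=Rx_1Rx_1=R^2yx_1$. Proposition \ref{prop:rot} gives $\tau^2\sigma_1=\sigma_{N-1}\tau^2$. Formula \eqref{Rr} with $r=2$ gives $R^2\sigma_1=\sigma_{N-1}R^2$, because the equivalence $S[-1]$ commutes with mutations. Therefore $yx_1$ commutes with $\sigma_1$, and
\[
yx_1=\sigma_1(yx_1)\sigma_1^{-1}=x_1x_2 .
\]
This is \eqref{artin} for $i=1$. Conjugation by $\sigma_{i-1}\sigma_i$ sends $\sigma_{i-1},x_{i-1},x_i$ to $\sigma_i,x_i,x_{i+1}$, so the general case follows by induction.

b) All $x_i$ commute with the shifts, since $x_1$ does and the shifts form a normal subgroup of $\fB$. By part a) we get $R^{-1}x_iR=x_1x_{i+1}x_1^{-1}$ for $i<N$. Arguing by induction,
\[
\tau^{r+1}=R^r\,x_1\cdots x_r\,Rx_1=R^{r+1}x_1\cdots x_{r+1}.
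\]

c) We have $x_i=b^{-1}x_1b$, where $b=\sigma_1^{-1}\cdots\sigma_{i-1}^{-1}$, and the first object of $b\bE$ is $E_i$. By Proposition \ref{prop:x1}, b), the operator $x_i$ permutes $\cS(\cD)$ and acts on $\kappa$ and $[X]$ via $s_i$. The reflection $s_i$ preserves $\chi(v,v)=(v|v)/2$, so it preserves genericity. Since $\chi(E_i,E_i)=1$, a generic $\kappa$ satisfies $\kappa_i\neq0$. It remains to recall Proposition \ref{prop:x1}, c).

d) By Lemma \ref{le:mut}, the composition of $b$ with a suitable shift is the identity on $\cS(\cD)$. The shifts commute with $x_i$. Hence $b^{-1}x_ib=x_i$ on $\cS(\cD)$, and we can apply part a).
\end{proof}

\subsection{The Coxeter element of a subcollection}

As above, let $\cC$ be generated by $E_1,\dots,E_r$ and let $S$ be the Serre functor of $\cC$.

\begin{proposition}\label{prop:cox}
Suppose that the following two conditions hold:
\begin{enumerate}
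\item[(i)] there are integers $h>0$ and $e\neq0$ such that $S^hE_i\cong E_i[h+e]$ for all $i\leq r$;
\item[(ii)] $\chi(E_i,E_j)$ is even and non-zero for some $i<j\leq r$.
\end{enumerate}
Let $c$ be the permutation $x_1\cdots x_r$ of $\cS^\circ(\cD)$.
\begin{enumerate}
\item[a)] The permutation $c$ has infinite order.
\item[b)] Suppose in addition that $r<N$, that $(\ |\ )$ is non-degenerate on $K_0(\cC)$, and that the Dynkin diagram of $\bE$ is connected. Then no positive power of $c$ commutes with all $x_1,\dots,x_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Let us first construct a class $s_0\in\cS^\circ(\cD)$ whose twisted complex lies in $\cC$. With $i,j$ as in (ii), let $X$ be the cone of a closed, non-exact morphism from a shift of $E_i$ to $E_j$. The two diagonal entries of a closed degree $0$ endomorphism of $X$ are equal. Hence $X$ has a connection whenever $\kappa_i=\kappa_j$. Choose $\kappa_1,\dots,\kappa_N\in\kk$ so that this is the only linear relation among them over $\mathbb{F}_2$. Then $\kappa(v)=0$ only if $v$ is congruent to $0$ or to $[E_i]+[E_j]$ modulo $2$. In both cases $\chi(v,v)$ is even, so $\kappa$ is generic. Let $s_0$ be the class of $X$ with any $\kappa$-connection.

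Next we follow the multiplicities. The operator $\tau$ permutes the polynomials $P_k$ cyclically. For $k>r$, the multiplicity of $E_k$ in an object depends only on the image of the object in the quotient by $\cC$, and there $L_\cC E_k\cong E_k$. Using $R^rc=\tau^r$ and \eqref{Rr}, we get
\begin{equation}\label{outside}
P_k(cs)=P_k(s),\qquad k>r,\quad s\in\cS .
\end{equation}
Let $\Delta\in\Br_r\ltimes\ZZ^r\subset\fB$ be the operator $R^r$ for collections of length $r$. It replaces $E_k$ by $SE_k[-1]$ for $k\leq r$ and it fixes the other objects. Suppose that $P_k(s)=0$ for all $k>r$. By \eqref{outside} the twisted complex of $cs$ lies in $\cC$. Its multiplicities with respect to $\Delta\bE$ and $R^r\bE$ are therefore the same, and the identity $R^rc=\tau^r$ gives
\[
P_k(\Delta cs)=P_k(s),\qquad 1\leq k\leq N .
\]
This holds for every directed category, so we can iterate it. The Hurwitz action of $\Br_r$ preserves the product $x_1\cdots x_r$, so $\Delta$ commutes with $c$. We get $P_k(\Delta^lc^ls_0)=P_k(s_0)$ for all $l\geq0$. By (i) and Lemma \ref{le:mut}, the operator $\Delta^h$ acts on $\cS(\cD)$ as the shift of $E_1,\dots,E_r$ by $e$. Therefore
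\begin{equation}\label{shift}
P_k(c^{hl}s_0)=q^{-el}\,P_k(s_0),\qquad 1\leq k\leq N,\quad l\geq0 .
\end{equation}
Since $e\neq0$ and $X\neq0$, the classes $c^{hl}s_0$ are pairwise distinct.

b) Let $H\subset K_0\otimes\QQ$ be the span of the orbit of $[X]$ under the group generated by $s_1,\dots,s_N$. By non-degeneracy, $(X|E_k)\neq0$ for some $k\leq r$, so $[E_k]\in H$. Since the Dynkin diagram is connected, $H$ contains all $[E_k]$. Hence there is a word $w$ in $x_1,\dots,x_N$ such that $P_k(ws_0)\neq0$ for some $k>r$. By \eqref{outside},
\begin{equation}\label{fixed}
P_k(c^{hl}ws_0)=P_k(ws_0)\neq0\qquad\mbox{for all } l\geq 0 .
\end{equation}

On the other hand, $w$ changes degrees by a bounded amount. More precisely, there is a constant $A$ such that for all $s\in\cS(\cD)$, every exponent occurring in $P_1(ws),\dots,P_N(ws)$ is within $A$ of an exponent occurring in $P_1(s),\dots,P_N(s)$. Indeed, $w$ is a product of rotations and elements of $\fB$. A rotation only permutes the $P_k$. For an element of $\fB$, the claim holds because each object of the old collection is a fixed twisted complex over the new one. By \eqref{shift}, all exponents occurring in the polynomials $P_k(wc^{hl}s_0)$ tend to infinity in absolute value as $l\to\infty$. Comparing with \eqref{fixed}, we see that $c^{hl}$ does not commute with $w$ for all large $l$. The statement follows.
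\end{proof}

\section{Singularities}\label{sec:sing}

\subsection{Braid monodromy and Lefschetz thimbles}

Let us return to the settings of Section \ref{sec:mon}. Let $M^\circ\subset M$ be the set of parameters $t$ for which $F(\cdot,t)$ has $N$ distinct critical values. Fix $t^\circ\in M^\circ$ and a distinguished system of paths from a regular value $\lambda^\circ$ to the critical values \cite{AGV}. We choose $\lambda^\circ$ so that $|\lambda^\circ|$ exceeds the absolute values of all critical values for all $t\in M$. Let $g_1,\dots,g_N\in G(f)$ be the corresponding simple loops.

The braid group acts transitively on the distinguished systems, and it transforms the tuple of simple loops by the Hurwitz action. A loop in $M^\circ$ based at $t^\circ$ drags our system of paths to another one, which is obtained from it by some $b\in\Br_N$. We call such $b$ a \emph{monodromy braid}. The Zariski--van Kampen theorem gives
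\begin{equation}\label{ZvK}
\tW(f)=\big\langle g_1,\dots,g_N\ \big|\ g_i^2=1,\ \ b*(g_1,\dots,g_N)=(g_1,\dots,g_N)\big\rangle ,
\end{equation}
where $b$ runs over all monodromy braids.

Let $Y_t$ be the part of the Milnor ball where $|F(x,t)|\leq|\lambda^\circ|$, and let $Z_t\subset\partial Y_t$ be the fiber over $\lambda^\circ$. The \emph{Fukaya--Seidel category} is the $\ZZ$-graded wrapped Fukaya category of $Y_t$ with a stop at $Z_t$, taken with coefficients in $\kk$. We use the following standard properties \cite{SeB,GPS1,GPS2}.
\begin{enumerate}
\item[(F1)] The category is invariant under deformations of the Liouville pair $(Y_t,Z_t)$. An isotopy of exact Lagrangian disks whose boundaries avoid the stop preserves the isomorphism class of the corresponding object, up to a shift.
\item[(F2)] For $t\in M^\circ$, the Lefschetz thimbles of any distinguished system form a full exceptional collection. Their directed $A_\infty$-category is the directed subcategory of the Fukaya category of $Z_t$ on the vanishing cycles. In particular, $K_0\cong Q$, and $(\ |\ )$ is the intersection form.
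\end{enumerate}
We replace this $A_\infty$-category for $t=t^\circ$ by the bar-cobar construction of its minimal model. The result is finite dimensional by directedness. Hence it is a directed category in our sense, which we denote by $\cD(f)$.

Suppose that $F(\cdot,t)$ has, for some $t\in M$, a critical point with germ $g$ and Milnor number $r$. We then say that \emph{$f$ deforms to $g$}. We need the following property (see \cite{AGV} and, for the symplectic statement, \cite{Kea14,Kea15}).
\begin{enumerate}
\item[(F3)] Any distinguished system for $g$ extends to a distinguished system for $f$, of which it forms the first $r$ paths. There is a homomorphism $G(g)\to G(f)$ that sends the simple loops of the first system to $g_1,\dots,g_r$, and $\cD(g)$ is quasi-isomorphic to $\cD(f)_{\leq r}$.
\end{enumerate}

\begin{proposition}\label{prop:action}
The assignment $g_i\mapsto x_i$ defines an action of $\tW(f)$ on $\cS^\circ(\cD(f))$.
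\end{proposition}

\begin{proof}
An elementary move of a distinguished system changes only one path. An object of a full exceptional collection is determined up to a shift by the other objects and its position. Therefore, by (F2), the thimbles of the system transformed by a braid $b$ form the collection $b\bE$, up to shifts.

The pairs $(Y_t,Z_t)$ form a smooth family over the whole ball $M$, including the parameters for which $F(\cdot,t)$ is not a Morse function. Since $M$ is contractible, we can trivialize this family. Along a loop in $M^\circ$ each thimble then moves by a Lagrangian isotopy in a fixed Liouville pair. By (F1), for every monodromy braid $b$ the collection $b\bE$ is isomorphic to $\bE$ up to shifts. Parts c) and d) of Theorem \ref{thm:refl} show that the $x_i$ satisfy the relations \eqref{ZvK}.
\end{proof}

The next statement is the well known fractional Calabi--Yau property. We recall the argument because the exact value of the shift is important for us.

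\begin{lemma}\label{le:CY}
If $g$ belongs to one of the families \eqref{three}, then $S^hE_i\cong E_i[h+2]$ in $\Tw\cD(g)$.
\end{lemma}

\begin{proof}
The principal part deforms to a constant multiple of $g$, and the two germs have the same Milnor number. By (F3) we may assume that $g$ is weighted homogeneous of degree $h$, with weights $w_0,\dots,w_n$. The additional variables have weight $h/2$.

The orbit of $t^\circ$ under the circle action is a loop in $M^\circ$ along which the critical values make $h$ full turns. Hence the $h$-th power of the full twist is a monodromy braid. The full twist acts on $\bE$ as the Serre functor. By the proof of Proposition \ref{prop:action}, we get $S^hE_i\cong E_i[D_i]$ for some integers $D_i$.

Let us compute $D_i$ in the Fukaya category of the Milnor fiber. Let $L_i$ be the graded vanishing cycle corresponding to $E_i$. Mutations correspond to Dehn twists \cite[Section 17]{SeB}, and the Dehn twist along a sphere acts on that sphere as the shift by $1-n$. Therefore $SE_i$ corresponds to $\mu(L_i)[n-1]$, where $\mu$ is the product of the Dehn twists, that is, the classical monodromy. According to Seidel \cite[Section 4c]{Se00}, $\mu^h$ acts on closed graded Lagrangians as the shift by $2(h-\sum_kw_k)$. We get
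\[
D_i=h(n-1)+2\Big(h-\sum_kw_k\Big)=\sum_{k=0}^n(h-2w_k).
\]
For the weights in \eqref{three} this number is $44$, $32$, and $26$ respectively.
\end{proof}

\subsection{Adjacencies}

The following lemma is a known consequence of Arnold's classification.

\begin{lemma}\label{le:adj}
If $f$ is not simple, simple elliptic, or a cusp, then $f$ deforms to a singularity of type $E_{12}$, $Z_{11}$, or $Q_{10}$.
\end{lemma}

\begin{proof}
Let us split off a non-degenerate quadratic form, so that the $2$-jet of $f$ is zero. If the corank is at most $3$, then Arnold's determinator \cite[Vol.~I, Chapter 16]{AGV} leaves the following possibilities, in suitable coordinates.
\begin{enumerate}
\item[(1)] The corank is $2$ and $f$ is the sum of $x^3$ and of monomials $x^iy^j$ with $2i+j\geq7$.
\item[(2)] The corank is $2$, the cubic part is zero, and the quartic part is divisible by $x^3$.
\item[(3)] The corank is $3$ and the cubic part has a singular point in $\mathbb{P}^2$ which is not a node. In other words, it has the form $\alpha x^2z+C(x,y)$ with $\alpha\in\CC$.
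\end{enumerate}
Let $g_0$ be the principal part of $E_{12}$, $Z_{11}$, or $Q_{10}$ respectively, without the quadratic term. In each case all monomials of $f$ have weighted degree at least $h$, and those of degree exactly $h$ occur in $g_0$. So $f+\varepsilon g_0$ has the required type for small $\varepsilon\neq0$.

If the corank is at least $4$, we reduce it to $4$ by adding small multiples of squares. A cubic form in four variables restricts to a form as in (3) on some hyperplane. Indeed, choose a point of the cubic surface at which the Hessian determinant vanishes. If the point is smooth, take the tangent plane. If it is singular, take a plane through it on which the quadratic part of the local equation has rank at most $1$. Adding a small multiple of the square of the equation of this hyperplane brings us to case (3).
\end{proof}

\subsection{The three minimal exceptional families}

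Let $g$ belong to one of the families \eqref{three}. Its Milnor lattice $Q$ has signature $(r-2,2)$. Let $\Omega$ be one of the two components of
\[
\{\omega\in Q\otimes\CC\ |\ (\omega|\omega)=0,\ (\omega|\overline\omega)<0\}.
\]
It is a $\CC^*$-bundle over a bounded symmetric domain, so $\pi_1(\Omega)\cong\ZZ$. Let $\Omega'$ be the complement in $\Omega$ of the mirrors of the vanishing cycles. We need the following two results.

\begin{enumerate}
\item[(L)] The group $W(g)$ is arithmetic and acts freely on $\Omega'$. The period map identifies $\Omega'/W(g)$ with the complement of the discriminant in the space of deformations of the principal part by terms of weighted degree less than $h$ (Looijenga \cite{Lo84,Lo03}). The fundamental group of this complement is $G(g)$, because the miniversal deformation is topologically trivial along the remaining parameter (Wirthm\"uller \cite{Wi}).

\item[(D)] Let $\mathbf{G}$ be the spin group of a rational quadratic form of signature $(k,2)$, $k\geq3$, and of Witt index $2$. Let $\widetilde\Gamma$ be the preimage of an arithmetic subgroup of $\mathbf{G}$ in the universal cover of $\mathbf{G}(\RR)$. Then the intersection of all finite index subgroups of $\widetilde\Gamma$ contains a non-zero subgroup of $\pi_1(\mathbf{G}(\RR))\cong\ZZ$ (Deligne \cite{De}, see also \cite{Ra}; the required congruence subgroup property is due to Kneser \cite{Kn}).
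\end{enumerate}

\begin{remark}
For a general exceptional unimodal singularity, the period map misses additional hyperplanes, which come from the other exceptional singularities in the deformation. There are none for the three families \eqref{three}. In agreement with this, the corresponding algebras of automorphic forms are freely generated by forms whose weights are those of the deformation parameters \cite{HU,WW}.
\end{remark}

\begin{proposition}\label{prop:three}
The group $K(g)$ is infinite cyclic and central in $\tW(g)$. Some non-zero subgroup of $K(g)$ is contained in every finite index subgroup of $\tW(g)$.
\end{proposition}

\begin{proof}
By (L), the kernel of the monodromy representation is $\pi_1(\Omega')$, and the squares of the simple loops are the loops around the mirrors. Hence $K(g)=\pi_1(\Omega)$, and $\tW(g)$ is the group of all lifts of elements of $W(g)$ to the universal cover $\widetilde\Omega$. The group $\pi_1(\Omega)$ is generated by an orbit of the circle action, which commutes with $W(g)$. So it is central.

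Let $\mathbf{G}$ be the spin group of $Q\otimes\QQ$, and choose an arithmetic subgroup that maps into $W(g)$. The universal cover of $\mathbf{G}(\RR)$ acts on $\widetilde\Omega$. This gives a homomorphism $\widetilde\Gamma\to\tW(g)$. It maps $\pi_1(\mathbf{G}(\RR))$ injectively into $\pi_1(\Omega)$, because the rotations of the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ multiply $\omega$ by phases. The preimage of a finite index subgroup of $\tW(g)$ has finite index in $\widetilde\Gamma$. It remains to apply (D).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Simple, simple elliptic, and cusp singularities}

If $f$ is simple, then $G(f)$ is the Artin group of the corresponding Dynkin diagram and its standard generators are simple loops \cite{Br}. So $\tW(f)$ is the Weyl group and $K(f)=1$.

Suppose that $f$ has type $T_{p,q,r}$. Let $W_T$ and $Q_T$ be the Weyl group and the root lattice of the star-shaped diagram with arms of lengths $p,q,r$. By the results of Looijenga \cite{Lo78,Lo81} and van der Lek \cite{vdL}, $G(f)$ is the extended Artin group of this diagram. This means that it is the fundamental group of the space of regular orbits of $W_T\ltimes Q_T$ on the tube domain over the interior of the Tits cone. The squares of the simple loops are the loops around the mirrors. The tube domain is convex, so
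\[
\tW(f)\cong W_T\ltimes Q_T .
\]
This group is linear, since it acts faithfully on $Q_T\otimes\RR$ by affine transformations.

The Milnor lattice is $Q_T\oplus\ZZ\delta$, where $\delta$ is in the radical \cite{Ga}. The group $W_T$ acts faithfully on $Q_T$, and a translation $v\in Q_T$ acts by $x\mapsto x\pm(x|v)\delta$. Hence $K(f)$ is the radical of $Q_T$. It is zero for a cusp. For a simple elliptic singularity it is infinite cyclic and fixed by $W_T$. This proves parts a) and b) of Theorem \ref{thm:main}.

\subsection{All other singularities}

Suppose now that $f$ is not simple, simple elliptic, or a cusp. By Lemma \ref{le:adj}, $f$ deforms to some $g$ from \eqref{three}. Let $r$ be the Milnor number of $g$. According to Gabrielov \cite{Ga}, $g$ has a distinguished basis in which two vanishing cycles have intersection number $\pm2$. We extend it as in (F3) and put
\[
z:=(g_1\cdots g_r)^h\ \in\ \tW(f).
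\]
The product $g_1\cdots g_r$ acts on the Milnor lattice of $g$ as the classical monodromy or its inverse, whose order divides $h$. It acts trivially on the orthogonal complement. Since the Milnor lattice of $g$ is non-degenerate, we get that $z\in K(f)$ and that $z$ is the image of an element of $K(g)$.

Let us apply Proposition \ref{prop:cox} to $\cD(f)$. Condition (i) holds with $e=2$ by (F3) and Lemma \ref{le:CY}. Condition (ii) holds by our choice of a basis. Under the action of Proposition \ref{prop:action}, the element $z$ acts as $c^h$. Therefore $z$ has infinite order.

The preimage in $\tW(g)$ of a finite index subgroup of $\tW(f)$ has finite index. By Proposition \ref{prop:three}, there is an integer $l>0$ such that $z^l$ belongs to every finite index subgroup of $\tW(f)$. This proves part c).

The first statement of part d) is contained in Proposition \ref{prop:three}. Suppose that $f$ does not have type $E_{12}$, $Z_{11}$, or $Q_{10}$. Then $r<N$, because by Arnold's classification each of these families is a whole $\mu$-constant class. The Dynkin diagram of a singularity is connected \cite{AGV}. By Proposition \ref{prop:cox}, b), the element $z\in K(f)$ is not central.

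Finally, suppose that $K(f)$ is cyclic. Then conjugation on $K(f)\cong\ZZ$ is given by a character $\tW(f)\to\{\pm1\}$. The loop $g_1$ commutes with $z$, because $K(g)$ is central in $\tW(g)$. Hence the character is trivial on $g_1$. Since the conjugates of $g_1$ generate $\tW(f)$, the character is trivial and $K(f)$ is central. This contradiction completes the proof. \qed

\end{document}
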